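\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs,mathtools}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\tEE}{\widetilde{\mathbb{E}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\SOS}{\mathsf{SOS}}
\newcommand{\GOE}{\mathsf{GOE}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\diag}{\mathsf{diag}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\main}{\mathsf{main}}
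\newcommand{\rem}{\mathsf{rem}}
\newcommand{\gh}{\mathsf{gh}}
\newcommand{\fC}{\mathscr{C}}
\newcommand{\fE}{\mathscr{E}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\bA}{\bm A}
\newcommand{\bC}{\bm C}
\newcommand{\bD}{\bm D}
\newcommand{\bE}{\bm E}
\newcommand{\bI}{\bm I}
\newcommand{\bK}{\bm K}
\newcommand{\bL}{\bm L}
\newcommand{\bM}{\bm M}
\newcommand{\bP}{\bm P}
\newcommand{\bQ}{\bm Q}
\newcommand{\bW}{\bm W}
\newcommand{\bY}{\bm Y}
\newcommand{\bZ}{\bm Z}

\title{A Tight Linear-Degree Sum-of-Squares Lower Bound\\ for the Sherrington-Kirkpatrick Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\bW$ be an $N \times N$ matrix from the gaussian orthogonal ensemble. We show that for every $\epsilon > 0$ there is a $c > 0$ such that, with high probability, the degree $cN$ sum-of-squares relaxation of $\max_{x \in \{\pm 1\}^N} N^{-1} x^\top \bW x$ has value at least $2 - \epsilon$. The best previous lower bound reached degree $N^{c_0}$ for a small constant $c_0$. Our bound has the optimal order: the degree $d$ relaxation is asymptotic to $\lambda_{\max}(\bW) \approx 2$ if and only if $d = o(N)$. The proof is a deterministic extension theorem for correlation matrices with a restricted isometry property. It also gives, at linear degree, the conjecture of Kunisky and Bandeira on extending the Montanari-Sen witness, and it applies to bounded symmetric couplings.
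\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Algorithms for the Sherrington-Kirkpatrick Hamiltonian}

For a real symmetric $N \times N$ matrix $\bW$, let
\[
\M(\bW) := \frac{1}{N}\max_{x \in \{\pm 1\}^N} x^\top \bW x .
\]
We write $\bW \sim \GOE(N)$ when the entries $W_{ij} \sim \sN(0, 1/N)$ for $i < j$ and $W_{ii} \sim \sN(0, 2/N)$ are independent. Up to sign, $\M(\bW)$ is then the ground-state energy of the Sherrington-Kirkpatrick (SK) model \cite{SK75}. By the Parisi formula \cite{Par79,Tal06} it converges to $2\mathsf{P}_* \approx 1.526$. Assuming a conjecture on the Parisi measure, Montanari \cite{Mon19} showed that a nearly optimal $x$ can be found in polynomial time.

\emph{Certification} asks instead for an upper bound on $\M(\bW)$ that is valid for every $\bW$ and small for typical $\bW$. The spectral certificate $\lambda_{\max}(\bW)$ converges to $2$, and exhaustive search gives the true value in exponential time. A low-degree calculation of Bandeira, Kunisky, and Wein \cite{BKW20} suggests that any constant improvement on $2$ needs nearly exponential time. The standard way to test such a prediction unconditionally is against the sum-of-squares (SOS) hierarchy.

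\begin{question}
\label{q:main}
What degree does SOS need to certify $\M(\bW) \leq 2 - \epsilon$ when $\bW \sim \GOE(N)$?
\end{question}

\noindent
We show that the answer is $\Theta(N)$ for every sufficiently small fixed $\epsilon > 0$.

\subsection{Basic notions of sum-of-squares relaxations}

We use the notation of \cite{KB21}. Degrees are always positive and even.

\begin{definition}
A \emph{degree $d$ pseudomoment matrix} is a matrix $\bZ \succeq \bm 0$, indexed by the subsets of $[N]$ of size at most $d/2$, such that $Z_{\varnothing\varnothing} = 1$ and $Z_{AB}$ is a function of $A \triangle B$. It \emph{extends} the matrix $(Z_{\{i\}\{j\}})_{i,j \in [N]}$. We write $\fE_d^N$ for the set of matrices that have such an extension, and
\[
\SOS_d(\bW) := \frac{1}{N}\max_{\bM \in \fE_d^N} \la \bW, \bM \ra .
\]
\end{definition}

The sets $\fE_d^N$ are convex and decrease with $d$. Each contains the cut polytope $\fC^N := \mathsf{conv}\{xx^\top : x \in \{\pm 1\}^N\}$, and $\fE_2^N$ is the set of \emph{correlation matrices}, the positive semidefinite matrices with unit diagonal. Hence $\M(\bW) \leq \SOS_d(\bW) \leq \lambda_{\max}(\bW)$.

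\subsection{Prior work on sum-of-squares lower bounds}

\paragraph{Degree 2}
Montanari and Sen \cite{MS16} proved that $\SOS_2(\bW) \to 2$. Given $\delta \in (0,1)$, let $\bP$ be the projector onto the span of the top $\lfloor \delta N \rfloor$ eigenvectors of $\bW$, and let $\bD$ be the diagonal part of $\bP$. Their feasible point is the \emph{Montanari-Sen witness}
\[
\bM^{(\delta)}(\bW) := \bD^{-1/2} \bP \bD^{-1/2}.
\]

\paragraph{Degrees 4 and 6}
The main theorem of Kunisky and Bandeira \cite{KB21} states that, for all $\alpha, \delta \in (0,1)$, the matrix
\[
\bM^{(\alpha,\delta)}(\bW) := (1-\alpha)\bM^{(\delta)}(\bW) + \alpha \bI
\]
lies in $\fE_4^N$ with high probability. They conjectured the same for every constant degree \cite[Conjecture 5.2]{KB21}. Mohanty, Raghavendra, and Xu \cite{MRX20} independently showed that $\SOS_4(\bW) \to 2$, using a general theorem that lifts degree 2 solutions to degree 4. Kunisky \cite{Kun20} reached degree 6. He also proved a deterministic higher-degree extension theorem under incoherence conditions, which applies to random projectors of high rank but not to those of rank $\delta N$. The form of our Theorem~\ref{thm:extension} follows these last two works.

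\paragraph{Polynomial degree}
The strongest earlier bound we know of is due to Ghosh, Jeronimo, Jones, Potechin, and Rajendran \cite{GJJPR20}. They proved that $\SOS_d(\bW) \to 2$ for $d \leq N^{c_0}$, where $c_0 > 0$ is a small unspecified constant. Their proof uses pseudocalibration \cite{BHKKMP19} and norm bounds for graph matrices. They also treat Boolean vectors in random subspaces of dimension $N^{2/3 + \epsilon}$, a regime that we do not address.

\section{Results}

Our main result extends the shrunken Montanari-Sen witness to linear degree. In particular it proves \cite[Conjecture 5.2]{KB21}.

\begin{theorem}
\label{thm:witness}
For all $\alpha, \delta \in (0,1)$ there is $c = c(\alpha,\delta) > 0$ such that, for $\bW \sim \GOE(N)$,
\[
\lim_{N \to \infty} \PP\left[\bM^{(\alpha,\delta)}(\bW) \in \fE_d^N \text{ for all } d \leq cN\right] = 1 .
\]
\end{theorem}

\begin{corollary}
\label{cor:value}
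For every $\epsilon > 0$ there is $c > 0$ such that, for $\bW \sim \GOE(N)$,
\[
\lim_{N \to \infty} \PP\left[\SOS_d(\bW) \geq 2 - \epsilon \text{ for all } d \leq cN\right] = 1 .
\]
\end{corollary}

\begin{proof}
By Corollary~\ref{cor:ms} below, $N^{-1}\la \bW, \bM^{(\delta)} \ra$ is the average of the top $\lfloor \delta N \rfloor$ eigenvalues of $\bW$, up to $o(1)$. For small $\delta$, the semicircle law makes this at least $2 - \epsilon/2$ with high probability. Since $N^{-1}\Tr(\bW) \to 0$, it remains to apply Theorem~\ref{thm:witness} with $\alpha < \epsilon/4$.
\end{proof}

The order of the degree cannot be improved. The next statement is a routine application of correlation rounding \cite{BRS11,RT12,JKR19}.

\begin{proposition}
\label{prop:upper}
There is an absolute constant $c_1 > 0$ such that, for each $c \in (0, \frac12]$ and $\bW \sim \GOE(N)$, with high probability $\SOS_d(\bW) \leq 2 - c_1c^{2/3}$ for all $d \geq cN$.
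\end{proposition}

\noindent
Together these answer Question~\ref{q:main}. For any sequence of degrees $d = d(N)$,
\[
\SOS_{d}(\bW) \to 2 \text{ in probability} \quad \Longleftrightarrow \quad d = o(N).
\]

The proof of Theorem~\ref{thm:witness} uses only one property of the witness, a restricted isometry property at every scale. Write $\bM_S$ for the principal submatrix indexed by $S$.

\begin{definition}
An $N \times N$ correlation matrix $\bM$ is \emph{$\beta$-incoherent} if
\[
\|\bM_S - \bI\|_{\op} \leq \beta \left(\frac{|S|}{N}\right)^{9/20} \quad \text{for all } S \subseteq [N].
\]
\end{definition}

\begin{theorem}
\label{thm:extension}
For all $\alpha \in (0,1)$ and $\beta > 0$ there are $c > 0$ and $N_0$ with the following property. If $N \geq N_0$ and $\bM$ is a $\beta$-incoherent $N \times N$ correlation matrix, then $(1-\alpha)\bM + \alpha \bI \in \fE_d^N$ for all $d \leq cN$.
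\end{theorem}

\noindent
Theorem~\ref{thm:witness} follows from this and Corollary~\ref{cor:ms}. We have not tried to optimize $c$ or the exponent $9/20$. Because Theorem~\ref{thm:extension} is deterministic, it also covers other couplings, such as random signs.

\begin{corollary}
\label{cor:bounded}
Corollary~\ref{cor:value} remains true if $\bW$ has zero diagonal and the $\sqrt{N}\,W_{ij}$, $i < j$, are i.i.d.\ from a fixed bounded symmetric law of variance $1$.
\end{corollary}

\paragraph{Organization}
Section~\ref{sec:prelim} collects notation and basic facts. Section~\ref{sec:construction} motivates and defines the pseudomoments, and reduces Theorem~\ref{thm:extension} to two lemmas. The first, on positive semidefiniteness, is proved in Sections~\ref{sec:first}, \ref{sec:main}, and~\ref{sec:corr}. The second, on the degree 2 pseudomoments, is proved in Section~\ref{sec:deg2}. Section~\ref{sec:complements} proves Proposition~\ref{prop:upper} and Corollary~\ref{cor:bounded}.

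\section{Preliminaries}
\label{sec:prelim}

\subsection{Glossary: variables, parameters, and constants}

Fix $\alpha$, $\beta$, and $\bM$ as in Theorem~\ref{thm:extension}. We call the elements of $[N]$ \emph{sites}.
\begin{itemize}
\item $\bK := \bM - \bI$, which has zero diagonal. When $\bM_S$ is invertible, $\bL^S := \bM_S^{-1}\bK_S$.
\item $\nu$ is a symmetric law on a set $\sX$ of four real numbers. For $x \sim \nu$, the square $x^2$ equals $1 - \vartheta$ with probability $2/(2 + \vartheta^2)$, and equals $1 + 2/\vartheta$ otherwise. Then $\EE x^2 = 1$ and $\EE x^4 = 3$, so \emph{the first five moments of $\nu$ are those of $\sN(0,1)$}.
\item $\sigma$ is the sign function on $\sX$, and $\rho := \EE|x|$. Since $\rho \to 1$ as $\vartheta \to 0$, we may fix $\vartheta = \vartheta(\alpha) \in (0,1)$ so that $\rho^2 > 1 - \alpha$.
\item $H_m$ are the Hermite polynomials, defined by $e^{ux - u^2/2} = \sum_m u^mH_m(x)/m!$. The orthonormal polynomials of $\nu$ are $e_0, \dots, e_3$. They form a basis of $L^2(\nu)$, and $e_k = H_k/\sqrt{k!}$ for $k \leq 2$.
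\item $\eta > 0$ is a small constant, and
\[
T := \lfloor \eta N \rfloor, \qquad \kappa := \beta(7\eta)^{9/20}, \qquad t := \sqrt{e\kappa}, \qquad \omega := \kappa^{3/4}.
\]
Thus $\|\bK_S\|_{\op} \leq \kappa$ whenever $|S| \leq 7T$. We always assume $d \leq T$.
\end{itemize}
Through Section~\ref{sec:corr}, constants in $O(\cdot)$ depend only on $\nu$ unless we say otherwise. The main relation among the parameters is
\begin{equation}
\label{eq:small}
\omega^3/\eta = 7^{81/80}\beta^{9/4}\eta^{1/80} \longrightarrow 0 \quad \text{as } \eta \to 0 .
\end{equation}
We take $\eta$ small in terms of $\alpha$ and $\beta$, then $c$ small, and then $N$ large.

\subsection{Other notation}

Expectations $\EE_x$ and $\EE_{x,x'}$ are over independent coordinates of law $\nu$. A prime marks a second copy of a variable and never a derivative. A real symmetric function $\Phi(u,u')$ is a \emph{positive kernel} if every finite matrix $(\Phi(u_a,u_b))_{a,b}$ is positive semidefinite. Positive kernels are closed under sums, products, and pointwise limits. They are also preserved when the same real substitution, multiplier, or differential operator is applied in both arguments.

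\subsection{Gaussian contractions}

We need gaussian integrals whose covariance is small but may be indefinite. For a complex symmetric $n \times n$ matrix $\bC$ and a power series $\Phi(u) = \sum_\mu \Phi_\mu u^\mu$ in $n$ variables, set
\[
\la u^\mu \ra_{\bC} := \partial_y^\mu\, e^{y^\top \bC y/2}\big|_{y = 0}, \qquad
\la \Phi \ra_{\bC} := \sum_\mu \Phi_\mu \la u^\mu \ra_{\bC}, \qquad
\|\Phi\|_s := \sum_\mu |\Phi_\mu| \sqrt{\mu!}\, s^{|\mu|}.
\]
We call $\la \Phi \ra_{\bC}$ the \emph{contraction} of $\Phi$ with covariance $\bC$. The norm $\|\cdot\|_s$ is multiplicative for functions of disjoint sets of variables.

\begin{proposition}
\label{prop:bound}
If $s^2 \geq e\|\bC\|_{\op}$, then $\sum_\mu |\Phi_\mu \la u^\mu \ra_{\bC}| \leq \|\Phi\|_s$.
\end{proposition}

\begin{proof}
Assume $\bC \neq \bm 0$. Cauchy's estimate on the torus $|y_j|^2 = \mu_j/\|\bC\|_{\op}$ gives
\[
|\la u^\mu \ra_{\bC}| \leq \mu!\,(e\|\bC\|_{\op})^{|\mu|/2}\prod_j \mu_j^{-\mu_j/2} \leq \sqrt{\mu!}\,s^{|\mu|}. \qedhere
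\]
\end{proof}

An entire function has \emph{type $b$} if it is bounded on $\CC^n$ by a multiple of $e^{b\|u\|_2^2}$. Cauchy's estimate then bounds $|\Phi_\mu|\sqrt{\mu!}$ by a multiple of $(2eb)^{|\mu|/2}$, so $\|\Phi\|_s < \infty$ when $2ebs^2 < 1$. If $\Phi$ vanishes to order $j$ at the origin, then
\begin{equation}
\label{eq:order}
\|\Phi\|_{s} \leq (s/s_0)^j\|\Phi\|_{s_0} \quad \text{for } s \leq s_0.
\end{equation}
In particular $\|\Phi\|_t = O(\kappa^{j/2})$ if such a function of finite type depends only on $\nu$.

\begin{proposition}
\label{prop:rules}
For every $b$ there is $c(b) > 0$, independent of the dimension, such that the following hold whenever $\Phi$ has type $b$, $\bA$ and $y$ are real, $\|\bA\|_{\op} \leq 2$, and $\|\bC\|_{\op} \leq c(b)$.
\begin{enumerate}
\item If $\bC$ is block diagonal, the blocks may be contracted one after another.
\item $\la \Phi(\bA u) \ra_{\bC} = \la \Phi \ra_{\bA\bC\bA^\top}$.
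\item If $\bA$ is symmetric and $\widetilde{\bC} := (\bI + \bC\bA)^{-1}\bC$, then
\begin{equation}
\label{eq:tilt}
\big\la e^{y^\top u - u^\top \bA u/2}\,\Phi(u) \big\ra_{\bC} = \det(\bI + \bC\bA)^{-1/2}\, e^{y^\top \widetilde{\bC} y/2}\, \big\la \Phi(u + \widetilde{\bC}y) \big\ra_{\widetilde{\bC}} .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:bound}, the series converge absolutely and locally uniformly in $\bC$. This gives the first rule, and shows that both sides of the other two are analytic in $\bC$. For real $\bC \succ \bm 0$ the contraction is the expectation under $\sN(0,\bC)$, and these two rules are a change of variables and a completion of the square. The general case follows by analytic continuation.
\end{proof}

Every function that we contract is a finite sum of polynomials times exponentials of polynomials of degree at most two. The quadratic parts have operator norm at most an absolute constant, so the type is also at most an absolute constant. Every covariance has norm at most $4\kappa$ on the variables that occur. Proposition~\ref{prop:rules} therefore applies throughout once $\kappa$ is small.

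One instance of \eqref{eq:tilt} will recur. For $|I| \leq 7T$ and $x \in \RR^I$,
\begin{equation}
\label{eq:pin}
\big\la e^{x^\top u - u^\top u/2}\Phi(u) \big\ra_{\bK_I} = \Lambda_I(x)\,\big\la \Phi(u + \bL^I x) \big\ra_{\bL^I}, \qquad \Lambda_I(x) := \frac{e^{x^\top \bL^I x/2}}{\sqrt{\det \bM_I}} .
\end{equation}

\subsection{Basic properties of the Montanari-Sen witness}

The following is the usual net argument for restricted isometry, as in \cite{BDDW08}.

\begin{proposition}
\label{prop:rip}
Let $\bP$ be a random symmetric $N \times N$ matrix with diagonal part $\bD$, and let $\sG$ be an event of probability $1 - o(1)$ on which $\bP \succeq \bm 0$. Suppose that there are numbers $a_N \to a > 0$ and a constant $C_0$ such that
\[
\PP\left[\sG \text{ and } |v^\top \bP v - a_N| > s\right] \leq C_0e^{-Ns^2/C_0}
\]
for all unit vectors $v$ and all $s > 0$. Then there is $\beta = \beta(a, C_0)$ such that $\bM = \bD^{-1/2}\bP\bD^{-1/2}$ is $\beta$-incoherent with high probability. Moreover, $\|\bM - \bP/a\|_{\op} \to 0$ in probability.
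\end{proposition}

\begin{proof}
For each $S$ of size $j$, take a $\frac14$-net of the unit sphere of $\RR^S$ with at most $9^j$ points. The norm of a symmetric matrix is at most twice the largest absolute value of its quadratic form on such a net. There are at most $(9eN/j)^j$ points for each $j$. Put $s_j^2 := 2C_0\frac{j}{N}\log\frac{9eN}{j}$. Since $\sum_{j=1}^N (9eN/j)^{-j} \to 0$, a union bound shows that, with high probability,
\[
\|\bP_S - a_N\bI\|_{\op} \leq 2s_{|S|} \quad \text{for all nonempty } S.
\]
In particular $\|\bD - a\bI\|_{\op} = o(1)$ and $\|\bP\|_{\op}$ is bounded, which gives the second assertion. Also $\|\bP_S - \bD_S\|_{\op} \leq 4s_{|S|}$, so $\|\bM_S - \bI\|_{\op} \leq 8s_{|S|}/a$ for large $N$. The first assertion follows because $u^{1/10}\log(9e/u)$ is bounded on $(0,1]$.
\end{proof}

\begin{corollary}
\label{cor:ms}
For $\bW \sim \GOE(N)$, the witness $\bM^{(\delta)}$ is $\beta(\delta)$-incoherent with high probability, and $\|\bM^{(\delta)} - \bP/\delta\|_{\op} \to 0$ in probability.
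\end{corollary}

\begin{proof}
By orthogonal invariance, $v^\top \bP v$ has the law of $u^\top \bP_0u$, where $\bP_0$ is a fixed projector of rank $\lfloor \delta N \rfloor$ and $u$ is uniform on the sphere. This is a $2$-Lipschitz function of $u$ with mean $\lfloor \delta N \rfloor/N$. L\'evy's concentration inequality \cite{Led01} gives the hypothesis of Proposition~\ref{prop:rip}.
\end{proof}

\section{Pseudomoment construction}
\label{sec:construction}

The first two subsections are motivation only. The proofs do not rely on them.

\subsection{Heuristic 1: reweighting a gaussian vector}

We would like a random $x \in \sX^N$ with covariance close to $\bM$, whose signs we could then take. On a small set $I$ there is a natural candidate. The function $\Lambda_I$ is the density of $\sN(0,\bM_I)$ relative to $\sN(0,\bI)$, and we may use it to reweight $\nu^{\otimes I}$. By \eqref{eq:pin},
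\[
\EE_x\Big[\Lambda_I(x)\prod_{i \in I}f_i(x_i)\Big] = \Big\la \prod_{i \in I}\EE_x\big[f_i(x)e^{u_ix - u_i^2/2}\big] \Big\ra_{\bK_I}.
\]
Since $\nu$ has five gaussian moments, a site with $f_i = 1$ contributes $1$ plus a function of norm $O(\kappa^3)$. To pass to $I = [N]$, we expand in these small functions and keep the terms with at most $T$ of them. The terms near the cutoff have total size about $\binom{N}{T}O(\kappa^3)^T$, which is exponentially small.

This is a form of pseudocalibration \cite{BHKKMP19,GJJPR20}, truncated by the number of sites. The use of a law with matching moments is familiar from non-gaussian component analysis \cite{DKS17,DKPP24}.

\subsection{Heuristic 2: factoring one site at a time}

When $d = cN$, the pseudomoment matrix has $\exp(O(c\log(1/c))N)$ rows. It is therefore enough to approximate it \emph{entrywise} by a positive semidefinite matrix, with an error that is exponentially small in $T$. No matrix norm estimates are then needed.

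To do so, we give each site a left and a right set of variables, and split its factor in two. The first part is a product of a left and a right function. Such parts combine into a positive kernel because $\bM \succeq \bm 0$, as in reflection positivity \cite{OS73}. The second part is a small, strictly positive remainder. It occurs at $O(T)$ sites, whose mutual interaction has norm at most $\kappa$, so its positivity survives.

The resulting matrix need not depend only on $A \triangle B$. We correct this with a determinant that cancels the unwanted terms exactly, in the spirit of the ghost determinant of Faddeev and Popov \cite{FP67}. The determinant can be written as an average over random signs, under a determinantal measure \cite{Lyo03}, and it too is absorbed by the remainder. This scheme forces one extra variable $h$ at each site of the construction.

\subsection{Precise construction details}

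\paragraph{Step 1: Truncated pseudomoments}
For $f : \sX \to \RR$, define
\[
D(h,x) := \sum_{m=0}^5\frac{h^mH_m(x)}{m!} + \kappa^{-12}h^{30}, \qquad
\Theta_f(u,h) := \EE_x\left[f(x)\,e^{ux - u^2/2}\,e^{-hx + h^2/2}D(h,x)\right].
\]
The function $e^{-hx + h^2/2}D(h,x) - 1$ is divisible by $h^6$. Hence, by the moments of $\nu$, the function $\Theta_1 - 1$ vanishes to order $6$. By the symmetry of $\nu$, the function $\Theta_\sigma$ is odd, and its linear part is $\rho u$. Applying \eqref{eq:order} separately to the two parts of $D$, and using $\kappa^{-12}\kappa^{15} = \kappa^3$, we get
\begin{equation}
\label{eq:theta}
\|\Theta_\sigma\|_t = O(1), \qquad \|\Theta_1 - 1\|_t = O(\kappa^3).
\end{equation}
Give each site variables $(u_i,h_i)$. Products of $\Theta$'s are always contracted with covariance $\bK \oplus \bK$ on $(u,h)$. For disjoint $F, S \subseteq [N]$ with $|F \cup S| \leq 7T$, let
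\[
\lambda(F,S) := \Big\la \prod_{i \in F}\Theta_\sigma(u_i,h_i)\prod_{i \in S}\big(\Theta_1(u_i,h_i) - 1\big) \Big\ra .
\]
Our candidate pseudomoments, for $|F| \leq d$ and $|A|, |B| \leq d/2$, are
\[
y_F := \sum_{S \subseteq [N] \setminus F,\ |S| \leq T}\lambda(F,S), \qquad Y_{AB} := y_{A \triangle B}.
\]
We will prove the following for all sufficiently small $\eta$.

\begin{lemma}[Approximate positivity]
\label{lem:psd}
There is $c = c(\alpha,\beta,\eta) > 0$ such that $\bY \succeq -e^{-\eta N/2}\bI$ for all large $N$ and all $d \leq cN$.
\end{lemma}

\begin{lemma}[Degree 2 pseudomoments]
\label{lem:deg2}
We have $y_\varnothing = 1 + O(N^{-7/20})$ and $y_{\{i,j\}} = \rho^2K_{ij} + O(N^{-23/20})$, with constants depending only on $\alpha$, $\beta$, and $\eta$.
\end{lemma}

The remaining two steps deduce Theorem~\ref{thm:extension} from these lemmas.

\paragraph{Step 2: Correction to satisfy positive semidefiniteness}
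By Lemma~\ref{lem:psd},
\[
\bZ := \frac{\bY + e^{-\eta N/2}\bI}{y_\varnothing + e^{-\eta N/2}}
\]
is a degree $d$ pseudomoment matrix. Let $\bM' \in \fE_d^N$ be the matrix that it extends. An $N \times N$ matrix with entries $o(1/N)$ has norm $o(1)$, and $\|\bK\|_{\op} \leq \beta$. So Lemma~\ref{lem:deg2} gives $\|\bM' - \bI - \rho^2\bK\|_{\op} = o(1)$, uniformly in $\bM$.

\paragraph{Step 3: Correction to match the degree 2 part}
Let $a := (1-\alpha)/\rho^2 \in (0,1)$. Then
\[
(1-\alpha)\bM + \alpha\bI = a\bM' + (1-a)(\bI + \bE),
\]
where $\bE$ has zero diagonal and $\|\bE\|_{\op} = o(1)$. Entrywise powers satisfy $\|\bE^{\circ k}\|_{\op} \leq \|\bE\|_{\op}^k$, so $\bI + (\sin(\frac{\pi}{2}E_{ij}))_{i,j}$ is a correlation matrix for large $N$. By the arcsine formula, the signs of a centered gaussian vector with this covariance have second moment matrix $\bI + \bE$. Thus $\bI + \bE \in \fC^N \subseteq \fE_d^N$, and Theorem~\ref{thm:extension} follows by convexity.

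\section{Proof of positive semidefiniteness: first steps}
\label{sec:first}

In this section we split the factor at one site, prove an exact identity for small sets of sites, and use it to write $\bY$ as a main term plus a correction term.

\subsection{Decomposing a single site}

We work with $4 \times 4$ matrices $P = (P_{kl}(h,h'))_{k,l=0}^3$ of real polynomials, which we also view as kernels
\[
P(h,h';x,x') := \sum_{k,l=0}^3P_{kl}(h,h')\,e_k(x)e_l(x'), \qquad x, x' \in \sX .
\]
Let $P_{ka,lb}$ be the coefficient of $h^ah'^b$ in $P_{kl}$. These numbers form the \emph{coefficient matrix} of $P$, with rows $(k,a)$ and columns $(l,b)$. If it is symmetric and positive semidefinite, then $P$ is a positive kernel in $(h,x)$.

For $0 \leq k \leq 3$ and $a \geq 0$, define scales, weights, and a norm by
\[
\Gamma_k := \kappa^{-(19-k)/20}, \qquad w_{ka} := \big(\omega^{3-k}\Gamma_k^a\big)^{1/2}, \qquad |P|_w := \max_{k,a,l,b}\frac{|P_{ka,lb}|}{w_{ka}w_{lb}} .
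\]
The exponents are chosen so that
\begin{equation}
\label{eq:scales}
\omega^{3-k}\Gamma_k^{15} = \kappa^{-12}, \qquad \kappa\Gamma_k \leq \kappa^{1/20}, \qquad (\omega\Gamma_k)^{-1} \leq \kappa^{1/20}.
\end{equation}
Define polynomials $G_{kl}$, for all $k, l \geq 0$, by
\begin{equation}
\label{eq:G}
e^{bh' + b'h + bb'} = \sum_{k,l \geq 0}G_{kl}(h,h')\frac{b^kb'^l}{\sqrt{k!\,l!}} .
\end{equation}
Finally, for $k, l \leq 3$, put $s_k := \sqrt{1 - \omega^{3-k}}$ and $P^{\main}_{kl} := s_ks_lG_{kl}$. Note that $s_3 = 0$.

\begin{lemma}
\label{lem:site}
For small $\kappa$ there are a \emph{remainder} $P^{\rem}$ and a \emph{ghost} $P^{\gh}$, of degree at most $15$ in each of $h$ and $h'$, with the following properties. Write $P := P^{\main} + P^{\rem}$ and $P^{\pm} := P^{\rem} \pm \kappa P^{\gh}$.
\begin{enumerate}
\item $P(h,h;x,x') = \One\{x = x'\}\,D(h,x)/\nu(x)$.
\item $(h - h')\,P^{\gh}(h,h';x,x') = (h - h' + x - x')\,P(h,h';x,x')$.
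\item $|P^{\pm}|_w = O(1)$, and the coefficient matrices of $e^{-\kappa\partial_h\partial_{h'}}P^{\pm}$ are symmetric and positive semidefinite.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that a matrix polynomial $R$ of bounded degree has \emph{grade $j$} if $R_{ka,lb} = O(\omega^{(j-k-l-a-b)/2})$ for all indices. In that case \eqref{eq:scales} gives
\begin{equation}
\label{eq:grade}
\frac{|R_{ka,lb}|}{w_{ka}w_{lb}} = O\big(\omega^{(j-6)/2}\kappa^{(a+b)/40}\big).
\end{equation}
If $R$ does not depend on $\kappa$, it has grade $j$ as soon as its coefficients with $k + l + a + b < j$ vanish.

Let $G = (G_{kl})_{k,l \leq 3}$. By \eqref{eq:G}, we have $G(0,0) = \bI$, and every monomial of $G_{kl}$ has degree at least $|k - l|$. Also $0 \leq 1 - s_ks_l \leq 2\omega^{3 - \max(k,l)}$. Since $2\max(k,l) = k + l + |k-l|$, it follows that
\begin{equation}
\label{eq:main-grade}
P^{\main} - G \text{ has grade } 6.
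\end{equation}

\emph{The remainder.} The polynomial $1 + u^{30} - \frac{1}{16}\sum_{a=0}^{15}u^{2a}$ is nonnegative on $\RR$, so it is a sum of squares. Hence there is a fixed $g(u,u') = \sum_{a,b=0}^{15}g_{ab}u^au'^b$ with $(g_{ab})$ symmetric, $(g_{ab}) \succeq \frac{1}{16}\bI$, and $g(u,u) = 1 + u^{30}$. Define
\begin{align*}
P^0_{kl}(h,h') &:= \One\{k = l\}\,\omega^{3-k}g\big(\sqrt{\Gamma_k}\,h, \sqrt{\Gamma_k}\,h'\big), \\
\Delta_{kl}(h) &:= \sum_{m=0}^5\frac{h^m}{m!}\EE_x[e_ke_lH_m] - P^{\main}_{kl}(h,h) - \One\{k = l\}\,\omega^{3-k}, \\
P^{\rem}(h,h') &:= P^0(h,h') + \tfrac12\big(\Delta(h) + \Delta(h')\big).
\end{align*}
By \eqref{eq:scales}, $P^0_{kk}(h,h) = \omega^{3-k} + \kappa^{-12}h^{30}$. Therefore $P_{kl}(h,h) = \EE_x[e_k(x)e_l(x)D(h,x)]$. This is Property 1, because $\sum_ke_k(x)e_k(x') = \One\{x = x'\}/\nu(x)$.

We next show that $\Delta$ is small. Setting $h' = h$ in \eqref{eq:G} and comparing with the Hermite generating function gives
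\[
G_{kl}(h,h) = \sum_m\frac{h^m}{m!}\,\EE_{\sN(0,1)}\left[\frac{H_kH_lH_m}{\sqrt{k!\,l!}}\right].
\]
When $k + l + m \leq 5$, this gaussian expectation equals $\EE_x[e_ke_lH_m]$. For $k, l \leq 2$ the reason is that the moments match. If $k$ or $l$ equals $3$, both vanish by orthogonality. Together with \eqref{eq:main-grade}, this shows that $\Delta$ has grade $6$. Moreover $\Delta(0) = 0$ by the choice of $s_k$. So \eqref{eq:grade} gives
\begin{equation}
\label{eq:rem}
|P^{\rem} - P^0|_w = O(\kappa^{1/40}), \qquad |P^{\rem}|_w = O(1).
\end{equation}

\emph{The ghost.} Let $X_{kl} := \EE_x[xe_ke_l]$, a tridiagonal matrix. Multiplying a kernel by $h - h' + x - x'$ corresponds to the operator
\[
\sB R := (h - h')R + XR - RX .
\]
By Property 1, $\sB P$ vanishes when $h = h'$. So $P^{\gh} := \sB P/(h - h')$ is a matrix polynomial of degree at most $15$ in each variable, and Property 2 holds. The kernels $P^{\main}$, $P^{\rem}$, and $P^{\gh}$ are invariant under $(h,x) \leftrightarrow (h',x')$, so their coefficient matrices are symmetric.

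To bound $\sB P$, let $\widehat{X}$ be the infinite symmetric matrix whose only nonzero entries are $\widehat{X}_{k,k+1} = \widehat{X}_{k+1,k} = \sqrt{k+1}$. On the generating function \eqref{eq:G}, multiplication by $\widehat{X}$ on the left acts as $b + \partial_b$, and on the right as $b' + \partial_{b'}$. Thus
\[
(h - h')G_{kl} + \sum_j\widehat{X}_{kj}G_{jl} - \sum_jG_{kj}\widehat{X}_{jl} = 0.
\]
Padding $X$ with zeros, we obtain for $k, l \leq 3$
\[
(\sB G)_{kl} = \sum_j(X - \widehat{X})_{kj}G_{jl} - \sum_jG_{kj}(X - \widehat{X})_{jl}.
\]
By the moments of $\nu$ and tridiagonality, $(X - \widehat{X})_{kj} = 0$ unless $k + j \geq 5$. A monomial $h^ah'^b$ of $G_{jl}$ has $a + b \geq j - l$. So every monomial in the first sum has $k + l + a + b \geq 5$, and the second sum is similar. Hence $\sB G$ has grade $5$. As $X$ is tridiagonal, $\sB$ lowers grades by at most one, so by \eqref{eq:main-grade} $\sB P^{\main}$ has grade $5$ as well. By \eqref{eq:grade}, $|\sB P^{\main}|_w = O(\omega^{-1/2})$.

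The weights increase with $a$, and $1 \leq w_{k+1,a}/w_{ka} \leq \omega^{-1/2}$ for $a \leq 15$. So \eqref{eq:rem} gives $|\sB P^{\rem}|_w = O(\omega^{-1/2})$. Altogether $|\sB P|_w = O(\omega^{-1/2})$.

It remains to divide by $h - h'$. Fix $k$ and $l$, and let $n_{a,b}$ be the coefficients of $(\sB P)_{kl}$. Then
\[
P^{\gh}_{ka,lb} = \sum_{j=0}^bn_{a+1+j,\,b-j} = -\sum_{j=0}^an_{a-j,\,b+1+j}.
\]
Use the first expression if $\Gamma_k \leq \Gamma_l$ and the second otherwise. The weight of each coefficient used is then at most $\Gamma_0^{1/2}w_{ka}w_{lb}$. Therefore
\begin{equation}
\label{eq:ghost}
\kappa|P^{\gh}|_w = O\big(\kappa\,\Gamma_0^{1/2}\omega^{-1/2}\big) = O(\kappa^{3/20}).
\end{equation}

\emph{Positivity.} By \eqref{eq:rem} and \eqref{eq:ghost}, $|P^{\pm} - P^0|_w = O(\kappa^{1/40})$. By \eqref{eq:scales}, $|\kappa\partial_h\partial_{h'}R|_w = O(\kappa^{1/20})|R|_w$ for $R$ of bounded degree. Divide each entry of the coefficient matrix of $e^{-\kappa\partial_h\partial_{h'}}P^{\pm}$ by $w_{ka}w_{lb}$. The result is the symmetric $64 \times 64$ matrix $\bI_4 \otimes (g_{ab}) + O(\kappa^{1/40})$, which is positive definite for small $\kappa$. This proves Property 3.
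\end{proof}

\subsection{Site factors}

Now give each site four variables $\xi, z, \xi', z'$, and abbreviate $h := z - \xi$ and $h' := z' - \xi'$. For a matrix polynomial $R$ and functions $f, f'$ on $\sX$, define
\[
V_R^{f,f'}(\xi,z,\xi',z') := e^{hh' - zz'}\,\EE_{x,x'}\left[f(x)e^{\xi x - \xi^2/2}\,f'(x')e^{\xi'x' - \xi'^2/2}\,R(h,h';x,x')\right].
\]
Functions of these variables are contracted with the covariance
\begin{equation}
\label{eq:cov}
\la \xi_i\xi_j \ra = \la \xi_i'\xi_j' \ra = \la z_iz_j' \ra = K_{ij}, \qquad \text{all other pairs } 0.
\end{equation}
On a set $I$ of sites, this covariance has operator norm $\|\bK_I\|_{\op}$.

The factor belonging to $P^{\main}$ splits into a left and a right half. Define
\begin{align*}
\phi_f(\xi,z') &:= e^{-\xi z'}\sum_{k=0}^2s_k\frac{z'^k}{\sqrt{k!}}\,\EE_x\left[f(x)e_k(x)e^{\xi x - \xi^2/2}\right], \\
(\phi \star \psi)(\xi,z,\xi',z') &:= \sum_{m \geq 0}\frac{1}{m!}\,\partial_{z'}^m\phi(\xi,z')\;\partial_z^m\psi(\xi',z).
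\end{align*}
The product $\star$ is bilinear, and
\begin{equation}
\label{eq:star}
e^{bz'} \star e^{b'z} = e^{bz' + b'z + bb'}.
\end{equation}
If we replace $b, b'$ by $b - \xi, b' - \xi'$, the right side becomes $e^{hh' - zz'}e^{bh' + b'h + bb'}$. Comparing coefficients with \eqref{eq:G} gives
\begin{equation}
\label{eq:factor}
\phi_f \star \phi_{f'} = V_{P^{\main}}^{f,f'} .
\end{equation}

\begin{lemma}
\label{lem:norms}
Let $f, f' \in \{1,\sigma\}$ and $\phi, \psi \in \{1, \phi_1 - 1, \phi_\sigma\}$. Then $\|V_{P^\pm}^{f,f'}\|_t$ and $\|\phi \star \psi\|_t$ are $O(1)$. Moreover, each of
\[
V_{P^\pm}^{1,1}, \qquad (\phi_1 - 1) \star 1, \qquad 1 \star (\phi_1 - 1), \qquad (\phi_1 - 1) \star (\phi_1 - 1)
\]
has norm $\|\cdot\|_t = O(\omega^3)$.
\end{lemma}

\begin{proof}
Each function is a linear combination of boundedly many functions that depend only on $\nu$, and we apply \eqref{eq:order} to each of these.

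The monomial $h^ah'^be_k(x)e_l(x')$ contributes to $V^{f,f'}$ a function vanishing to order $a + b$. If $f = f' = 1$, the order is at least $a + b + k + l$, since $e_k$ is orthogonal to $H_m$ for $m < k$. Now $w_{ka}\kappa^{a/2} \leq 1$ and $w_{ka}\kappa^{(a+k)/2} \leq \omega^{3/2}$, by \eqref{eq:scales} and $\kappa \leq \omega$. The claims about $V$ thus follow from $|P^\pm|_w = O(1)$.

The bound $\|\phi \star \psi\|_t = O(1)$ holds because $0 \leq s_k \leq 1$. For the rest, let $c_k(\xi) := \EE_x[e_k(x)e^{\xi x - \xi^2/2}]$ and
\[
\chi_k := e^{-\xi z'}c_k(\xi)\frac{z'^k}{\sqrt{k!}} \quad (k \leq 2), \qquad \chi_3 := \chi_0 + \chi_1 + \chi_2 - 1.
\]
By the moments of $\nu$, $c_k(\xi) - \xi^k/\sqrt{k!}$ is divisible by $\xi^{6-k}$ for $k \leq 2$. Writing $1 = e^{-\xi z'}\sum_k(\xi z')^k/k!$, we see that for each $k \leq 3$ the function $\chi_k$ is divisible by $\xi^k$ and vanishes to order $2k$. Also
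\[
\phi_1 - 1 = \chi_3 + \sum_{k \leq 2}(s_k - 1)\chi_k,
\]
where the coefficient of $\chi_k$ has absolute value at most $\omega^{3-k}$. Hence $(\phi_1 - 1) \star 1$ and $1 \star (\phi_1 - 1)$ have norm $O(\sum_k\omega^{3-k}\kappa^k) = O(\omega^3)$. Finally, $\chi_k \star \chi_l$ is divisible by $\xi^k\xi'^l$. So the last function has norm $O((\sum_k\omega^{3-k}\kappa^{k/2})^2) = O(\omega^3)$.
\end{proof}

\subsection{An exact identity on small sets}

In products over sites, the factor indexed by $i$ is evaluated at the variables of site $i$. The right side of the next identity depends on $f_i$ and $f_i'$ only through their product. This is the source of the dependence on $A \triangle B$.

\begin{lemma}
\label{lem:identity}
If $|I| \leq 7T$, then for all functions $f_i, f_i'$ on $\sX$,
\begin{equation}
\label{eq:identity}
\sum_{J \subseteq I}\det(\bK_J)\,\Big\la \prod_{i \in J}V_{P^{\gh}}^{f_i,f_i'}\prod_{i \in I \setminus J}V_P^{f_i,f_i'} \Big\ra = \Big\la \prod_{i \in I}\Theta_{f_if_i'} \Big\ra .
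\end{equation}
\end{lemma}

\begin{proof}
Write $\bL = \bL^I$ and fix $x, x' \in \sX^I$. Apply \eqref{eq:tilt} to absorb the factor
\[
\exp\big(x^\top\xi - \tfrac12\xi^\top\xi + x'^\top\xi' - \tfrac12\xi'^\top\xi' - z^\top z'\big).
\]
This produces the prefactor $\Lambda_I(x)\Lambda_I(x')/\det\bM_I$, shifts $\xi$ by $\bL x$ and $\xi'$ by $\bL x'$, and replaces $\bK_I$ by $\bL$ in \eqref{eq:cov}.

What remains depends only on $(h,h')$. All four blocks of the covariance of this pair now equal $\bL$. By the second rule of Proposition~\ref{prop:rules}, we may therefore put
\[
h = \zeta - \bL x, \qquad h' = \zeta - \bL x',
\]
and contract the single vector $\zeta$ with covariance $\bL$. Let $p_i := P(h_i,h_i';x_i,x_i')$, and define $p_i^{\gh}$ in the same way from $P^{\gh}$. The sum over $J$ is the expansion of a determinant in principal minors, so the left side of \eqref{eq:identity} equals
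\[
\EE_{x,x'}\left[\prod_if_i(x_i)f_i'(x_i') \cdot \frac{\Lambda_I(x)\Lambda_I(x')}{\det\bM_I}\,\Big\la e^{h^\top h'}\det\big(\diag(p) + \diag(p^{\gh})\bK_I\big) \Big\ra_{\bL}\right].
\]

Suppose that $x \neq x'$, and let $v := \bM_I^{-1}(x - x') \neq 0$. Then $\bK_Iv = h' - h$, and so $v = x - x' + h - h'$. Property 2 of Lemma~\ref{lem:site} says that $p_iv_i + p_i^{\gh}(\bK_Iv)_i = 0$ for every $i$. The determinant therefore vanishes for every $\zeta$.

Suppose that $x = x'$. Then $h = h'$, and Property 2 gives $P^{\gh}(\cdot,\cdot\,;x_i,x_i) = P(\cdot,\cdot\,;x_i,x_i)$. The determinant is $\det(\bM_I)\prod_ip_i$, and $p_i = D(h_i,x_i)/\nu(x_i)$ by Property 1. So the left side of \eqref{eq:identity} equals
\[
\EE_x\left[\prod_i(f_if_i')(x_i) \cdot \Lambda_I(x)^2\,\Big\la \prod_ie^{h_i^2}D(h_i,x_i) \Big\ra_{\bL}\right], \qquad h = \zeta - \bL x .
\]
The right side has the same value. To see this, write $e^{-h_ix_i + h_i^2/2} = e^{-h_ix_i - h_i^2/2}e^{h_i^2}$ in $\Theta$, and apply \eqref{eq:pin} to $u$ with the vector $x$ and to $h$ with the vector $-x$.
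\end{proof}

\subsection{The main term and the correction term}

From here on $R$ denotes a set of sites. For $|R| \leq 2T$ and $\theta \in \{\pm 1\}^R$, let
\[
\pi_R(\theta) := 2^{-|R|}\det\big(\bI + \kappa^{-1}\diag(\theta)\bK_R\big) = 2^{-|R|}\sum_{J \subseteq R}\kappa^{-|J|}\det(\bK_J)\prod_{i \in J}\theta_i .
\]
The real matrix $\kappa^{-1}\diag(\theta)\bK_R$ has norm at most $1$, so $\pi_R \geq 0$. The second expression shows that $\pi_R$ is a probability measure under which $\prod_{i \in J}\kappa\theta_i$ has mean $\det(\bK_J)$. Writing $P^{\theta_i}$ for $P^\pm$ according to the sign of $\theta_i$, we get
\begin{equation}
\label{eq:signs}
\sum_\theta\pi_R(\theta)\prod_{i \in R}V_{P^{\theta_i}}^{f_i,f_i'} = \sum_{J \subseteq R}\det(\bK_J)\prod_{i \in J}V_{P^{\gh}}^{f_i,f_i'}\prod_{i \in R \setminus J}V_{P^{\rem}}^{f_i,f_i'} .
\end{equation}

Let $|A|, |B| \leq d/2$. A \emph{configuration} for $(A,B)$ is a triple $(R,U,U')$ of sets of sites such that $U$ is disjoint from $A \cup R$ and $U'$ is disjoint from $B \cup R$. Put
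\[
f_i := \begin{cases}\sigma & i \in A, \\ 1 & i \notin A,\end{cases} \qquad\qquad
\psi_i := \begin{cases}\phi_\sigma & i \in A, \\ \phi_1 - 1 & i \in U, \\ 1 & \text{otherwise},\end{cases}
\]
and define $f_i'$ and $\psi_i'$ in the same way from $B$ and $U'$. Set
\begin{align}
q_{AB}(R,U,U') &:= \sum_\theta\pi_R(\theta)\,\Big\la \prod_{i \in R}V_{P^{\theta_i}}^{f_i,f_i'}\prod_{i \notin R}\psi_i \star \psi_i' \Big\ra, \label{eq:q} \\
Q_{AB} &:= \sum_{|R|,\,|U|,\,|U'|\, \leq\, 2T}q_{AB}(R,U,U'), \nonumber
\end{align}
where the last sum is over configurations. Since $1 \star 1 = 1$, each contraction involves at most $6T + d \leq 7T$ sites. We call $\bQ$ the \emph{main term} and $\bY - \bQ$ the \emph{correction term}.

\begin{lemma}[Control of main term]
\label{lem:main}
For small $\eta$, we have $\bQ \succeq \bm 0$.
\end{lemma}

\begin{lemma}[Control of correction term]
\label{lem:corr}
There is $C_1 = C_1(\nu) \geq 1$ such that, for small $\eta$, we have $|Y_{AB} - Q_{AB}| \leq 2C_1^d\,2^{-T}$ for all $A$ and $B$.
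\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:psd}]
If $d \leq cN$, the matrices have at most $(e/c)^{cN}$ rows. By Lemma~\ref{lem:corr}, $\|\bY - \bQ\|_{\op} \leq 2(eC_1/c)^{cN}2^{-T}$. For $c < \eta$ small enough and $N$ large, this is at most $e^{-\eta N/2}$. Now apply Lemma~\ref{lem:main}.
\end{proof}

\section{Proof of positive semidefiniteness: main term}
\label{sec:main}

In this section we prove Lemma~\ref{lem:main}. Fix $R$ and $\theta$. The conditions on $U$ do not involve $(B,U')$, and conversely. So it suffices to show that the contraction in \eqref{eq:q} is a positive kernel in the arguments $(A,U)$ and $(B,U')$.

For a real symmetric matrix $\bC$, let $[\bC]$ denote the covariance on $(z,z')$ with $\la z_iz_j' \ra = C_{ij}$ and $\la z_iz_j \ra = \la z_i'z_j' \ra = 0$. For $h, h' \in \RR^R$ and $x, x' \in \sX^R$, define
\[
\Phi(h,h';x,x') := \prod_{i \in R}e^{h_ih_i'}P^{\theta_i}(h_i,h_i';x_i,x_i'), \qquad
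\Psi(h,h';x,x') := \big\la \Phi(h + z, h' + z';x,x') \big\ra_{[\bL^R]} .
\]

\begin{claim}
\label{claim:psi}
$\Psi$ is a positive kernel in $(h,x)$.
\end{claim}

\begin{proof}
Let $\tau := \kappa/(1-\kappa)$. Since $\|\bK_R\|_{\op} \leq \kappa$, we have $\bL^R + \tau\bI \succeq \bm 0$. By the first two rules of Proposition~\ref{prop:rules}, we may compute $\Psi$ by applying the covariance $[-\tau\bI]$ and then the covariance $[\bL^R + \tau\bI]$.

The first step acts on each site separately. By \eqref{eq:tilt},
\[
\big\la e^{(h+z)(h'+z')}P^\pm(h + z, h' + z') \big\ra_{[-\tau]} = (1-\kappa)\,e^{(1-\kappa)hh'}\,\big(e^{-\kappa\partial_h\partial_{h'}}P^\pm\big)\big((1-\kappa)h, (1-\kappa)h'\big).
\]
This is a positive kernel by Property 3 of Lemma~\ref{lem:site}, and hence so is the product over $i \in R$.

For the second step, write $\bL^R + \tau\bI = \sum_jv_jv_j^\top$ with real $v_j$. The step applies the operator
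\[
\sum_{m \geq 0}\frac{1}{m!}\Big(\sum_j(v_j^\top\partial_h)(v_j^\top\partial_{h'})\Big)^m,
\]
each term of which preserves positive kernels.
\end{proof}

Next we include the sites of $R^c = [N] \setminus R$. Let
\[
\bA := \bM_R^{-1}\bK_{R,R^c}, \qquad \bm\Sigma := \bM_{R^c} - \bK_{R^c,R}\bM_R^{-1}\bK_{R,R^c}.
\]
The matrix $\bm\Sigma$ is a Schur complement of $\bM$, so $\bm\Sigma \succeq \bm 0$. This is the only place where we use that the whole matrix $\bM$ is positive semidefinite.

\begin{claim}
\label{claim:schur}
Let $b, b' \in \RR^{R^c}$ have supports whose union with $R$ has at most $7T$ elements. Then, for real $\xi$ and $\xi'$,
\begin{multline}
\label{eq:schur}
\Big\la e^{b^\top z'_{R^c} + b'^\top z_{R^c} + b^\top b'}\,e^{-z_R^\top z_R'}\,\Phi(z_R - \xi_R, z_R' - \xi_R';x,x') \Big\ra_{[\bK]} \\
= \frac{e^{b^\top\bm\Sigma b'}}{\det\bM_R}\,\Psi(\bA b - \xi_R, \bA b' - \xi_R';x,x').
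\end{multline}
\end{claim}

\begin{proof}
Let $\bm\Pi$ be the coordinate projector onto $R$. Block inversion gives $\det(\bI + \bK\bm\Pi) = \det\bM_R$ and
\[
\widetilde{\bK} := (\bI + \bK\bm\Pi)^{-1}\bK = \begin{bmatrix}\bL^R & \bA \\ \bA^\top & \bm\Sigma - \bI\end{bmatrix}.
\]
The same formulas hold after restricting every matrix to a set of sites containing $R$. Apply \eqref{eq:tilt} on the sites that occur. It gives the prefactor $e^{b^\top(\bm\Sigma - \bI)b'}/\det\bM_R$ and the new covariance $[\widetilde{\bK}]$, and it shifts $z_R$ by $\bA b$ and $z_R'$ by $\bA b'$. Multiplying by $e^{b^\top b'}$ gives \eqref{eq:schur}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
The right side of \eqref{eq:schur} is defined for all real $b$ and $b'$. By Claim~\ref{claim:psi} and $\bm\Sigma \succeq \bm 0$, it is a positive kernel in $(b,\xi,x)$. It does not depend on $A$, $U$, $B$, or $U'$.

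In \eqref{eq:q}, first contract $(z,z')$ with $\xi$ and $\xi'$ held fixed and real. The function $\prod_{i \notin R}\psi_i(\xi_i,z_i')$ is a finite sum of terms
\[
c(\xi)\;\partial_b^\mu\, e^{b^\top z'_{R^c}}\Big|_{b = b(\xi)},
\]
where $c$ is real and $b_i(\xi) \in \{0,-\xi_i\}$. Both $\mu$ and $b(\xi)$ are supported on $(A \cup U) \setminus R$, and the terms depend only on $(A,U)$. By \eqref{eq:star}, the contraction in $(z,z')$ is therefore obtained from the kernel \eqref{eq:schur} as follows. In the first argument, apply these operations in $b$, multiply by $\prod_{i \in R}f_i(x_i)e^{\xi_ix_i - \xi_i^2/2}$, and average over $x$. In the second argument, do the same with $(B,U')$. The result is a positive kernel in $(A,U,\xi)$.

The covariance \eqref{eq:cov} does not couple $\xi$ with $\xi'$. By absolute convergence, the remaining contraction is the limit as $j \to \infty$ of applying $\sum_{m \leq j}\frac{1}{m!}(\frac12\partial^\top\bK\partial)^m$ at the origin, once in $\xi$ and once in $\xi'$. This leaves a positive kernel in $(A,U)$, as required.
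\end{proof}

\section{Proof of positive semidefiniteness: correction term}
\label{sec:corr}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
Fix $A$ and $B$, and let $E := A \cup B$ and $F := A \triangle B$. Call $(R \cup U \cup U') \setminus E$ the \emph{support} of a configuration. Let $q(S)$ be the sum of the terms of $Q_{AB}$ with support $S$.

Suppose first that $|S| \leq T$, and let $I := E \cup S$. Since $|I| \leq 2T$, every configuration with $R, U, U' \subseteq I$ occurs in $Q_{AB}$. Fix $R \subseteq I$. Summing over $U$ and $U'$ turns the factor at each $i \in I \setminus R$ into $\phi_{f_i} \star \phi_{f_i'}$, which is $V_{P^{\main}}^{f_i,f_i'}$ by \eqref{eq:factor}. Now use \eqref{eq:signs}, and for each $J$ sum over the sets $R$ with $J \subseteq R \subseteq I$. As $P = P^{\main} + P^{\rem}$, the result is the left side of \eqref{eq:identity}. Since $\sigma^2 = 1$, Lemma~\ref{lem:identity} gives
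\[
\sum_{S' \subseteq S}q(S') = \Big\la \prod_{i \in F}\Theta_\sigma\prod_{i \in (A \cap B) \cup S}\Theta_1 \Big\ra = \sum_{S' \subseteq S}\ \sum_{S_0 \subseteq A \cap B}\lambda(F, S' \cup S_0).
\]
By induction on $|S|$, it follows that $q(S) = \sum_{S_0 \subseteq A \cap B}\lambda(F, S \cup S_0)$ whenever $|S| \leq T$. Comparing with the definition of $y_F$, we find
\begin{equation}
\label{eq:difference}
Q_{AB} - Y_{AB} = \sum_{\substack{S \cap F = \varnothing \\ |S \setminus E| \leq T < |S|}}\lambda(F,S) + \sum_{\substack{S \cap E = \varnothing \\ |S| > T}}q(S).
\end{equation}

Every term on the right has more than $T$ small factors. By Proposition~\ref{prop:bound}, \eqref{eq:theta}, and Lemma~\ref{lem:norms}, there is $C = C(\nu) \geq 1$ such that $C^d(C\omega^3)^{|S|}$ bounds $|\lambda(F,S)|$, and also bounds $|q_{AB}(R,U,U')|$ for each configuration with support $S$. Here we use that $\pi_R$ is a probability measure. Each site is in $R$ or has one of four patterns of membership in $U$ and $U'$, so at most $5^{d + |S|}$ configurations have support $S$. For $s > T$ we have $\binom{N}{s} \leq (e/\eta)^s$. Therefore \eqref{eq:difference} gives
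\[
|Q_{AB} - Y_{AB}| \leq 2(5C)^d\sum_{s > T}\left(\frac{5eC\omega^3}{\eta}\right)^s .
\]
By \eqref{eq:small}, the ratio in this series is at most $\frac12$ for small $\eta$. The lemma follows with $C_1 = 5C$.
\end{proof}

\section{Computing the degree 2 pseudomoments}
\label{sec:deg2}

\begin{proof}[Proof of Lemma~\ref{lem:deg2}]
Let $|F| \in \{0,2\}$ and $|S| = s$ with $1 \leq s \leq T$, and put $p := (s/T)^{9/20}$. By incoherence, $\|\bK_{F \cup S}\|_{\op} \leq \beta(3s/N)^{9/20} \leq \kappa p$. We may thus apply Proposition~\ref{prop:bound} at the scale $t\sqrt{p}$. By \eqref{eq:order} and \eqref{eq:theta}, there is $C = C(\nu) \geq 1$ with
\[
\|\Theta_\sigma\|_{t\sqrt{p}} \leq C\sqrt{p}, \qquad \|\Theta_1 - 1\|_{t\sqrt{p}} \leq C\kappa^3p^3.
\]
For large $N$ we have $N/T \leq 2/\eta$, and by \eqref{eq:small} we may assume $2eC\kappa^3/\eta \leq \frac12$. Then
\[
\sum_{|S| = s}|\lambda(F,S)| \leq C^2p^{|F|/2}\left(\frac{eN}{s}\,C\kappa^3p^3\right)^s \leq C^2\,2^{-s}\left(\frac{s}{T}\right)^{9|F|/40 + 7s/20}.
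\]
For $F = \varnothing$, the sum of these bounds over $s \geq 1$ is $O(N^{-7/20})$. Since $\lambda(\varnothing,\varnothing) = 1$, this proves the first estimate. For $F = \{i,j\}$, the sum over $s \geq 2$ is $O(N^{-23/20})$.

It remains to treat $F = \{i,j\}$ and $s \leq 1$. Here $\lambda(F,S)$ is a power series in the off-diagonal entries of $\bK_{F \cup S}$. The series converges near zero and does not depend on $N$, and each entry is $O(N^{-9/20})$. Since $\bK$ has zero diagonal, the contraction pairs every variable with a variable at another site.

The function $\Theta_\sigma$ is odd with linear part $\rho u$, so
\[
\lambda(F,\varnothing) = \rho^2K_{ij} + O(|K_{ij}|^3) = \rho^2K_{ij} + O(N^{-27/20}).
\]
The function $\Theta_1 - 1$ vanishes to order $6$, so each term of $\lambda(F,\{k\})$ contains at least six entries of $\bK$. Hence $\sum_k|\lambda(F,\{k\})| = O(N \cdot N^{-54/20})$. Both errors are $O(N^{-23/20})$.
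\end{proof}

This completes the proofs of Theorems~\ref{thm:extension} and~\ref{thm:witness}.

\section{Tightness and other couplings}
\label{sec:complements}

\subsection{The matching upper bound}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By monotonicity we may take $d$ to be the least even integer with $d \geq cN$. Let $k := d/2 - 1$, so that $k \geq cN/3$ for large $N$. Let $\bM \in \fE_d^N$, and let $\tEE$ be the linear functional on functions of degree at most $d$ on $\{\pm 1\}^N$ defined by an extension of $\bM$.

We first recall correlation rounding \cite{BRS11,RT12}. Choose sites $j_1, \dots, j_k$ independently and uniformly. For $s \leq k$, the indicator $q$ of an assignment to $x_{j_1}, \dots, x_{j_s}$ has degree at most $s$ and satisfies $q = q^2$. So the numbers $\tEE q$ form a probability distribution on assignments. By Cauchy-Schwarz, assignments with $\tEE q = 0$ do not contribute to moments of degree at most two. For the others, let $m^{(s)}$ and $\bC^{(s)}$ be the mean and covariance of $x$ under $\tEE[q\,\cdot\,]/\tEE q$. Then
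\[
\bC^{(s)} \succeq \bm 0, \qquad C^{(s)}_{ii} = 1 - (m^{(s)}_i)^2, \qquad \bM = \EE\big[m^{(s)}m^{(s)\top} + \bC^{(s)}\big].
\]
Conditioning on $x_j$ lowers the expected variance of $x_i$ by $C_{ij}^2/C_{jj} \geq C_{ij}^2$, where $0/0 := 0$. Thus $\EE\Tr\bC^{(s)} - \EE\Tr\bC^{(s+1)} \geq \EE\|\bC^{(s)}\|_F^2/N$, and some $s < k$ has $\EE\|\bC^{(s)}\|_F^2 \leq N^2/k \leq 3N/c$. Fix this $s$ and drop it from the notation.

Fix $\tau \in (0,1)$. The following three bounds hold with high probability.
\begin{enumerate}
\item $\lambda_{\max}(\bW) \leq 2 + o(1)$.
\item $m^\top\bW m \leq 1.7N$ for all $m \in [-1,1]^N$. Indeed, $N^{-1}x^\top\bW x \sim \sN(0,2/N)$ for each Boolean $x$, so a union bound gives $\M(\bW) \leq 2\sqrt{\log 2} + o(1) < 1.67$. Rounding $m$ independently to signs changes the expected value by at most $\sum_i|W_{ii}| = o(N)$.
\item The positive part of $\bW - (2-\tau)\bI$ has squared Frobenius norm at most $\tau^{7/2}N$. This follows from the first bound and the semicircle law, whose density at distance $u$ from the edge is at most $\sqrt{u}/\pi$.
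\end{enumerate}
Combining the first two bounds with weights $1 - \tau/2$ and $\tau/2$, and then using the third, we get
\[
m^\top\bW m \leq (2-\tau)\|m\|_2^2 + 0.85\tau N + o(N), \qquad
\la \bW, \bC \ra \leq (2-\tau)\Tr\bC + \tau^{7/4}\sqrt{N}\,\|\bC\|_F .
\]
Since $\|m\|_2^2 + \Tr\bC = N$, adding and averaging gives
\[
\SOS_d(\bW) \leq 2 - 0.15\tau + \tau^{7/4}\sqrt{3/c} + o(1).
\]
Take $\tau$ to be a small absolute multiple of $c^{2/3}$.
\end{proof}

\subsection{Bounded couplings}

\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
We use three standard facts about such $\bW$. Its empirical spectral distribution converges to the semicircle law $\mu_{\mathrm{sc}}$ on $[-2,2]$. Its norm converges to $2$ in probability \cite{FK81}. Finally, Talagrand's inequality \cite{Led01} gives $\PP[|g(\bW) - \EE g(\bW)| > s] \leq Ce^{-Ns^2/C}$ for every convex $g$ that is $1$-Lipschitz in the Frobenius norm, where $C$ depends only on the law of the entries.

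The functions $u \mapsto 1/(E - u)$ with $E \geq 4$ span a dense subspace of $C[-3,3]$, because a signed measure that annihilates them has all moments zero. So their span contains an $f$ with
\[
f > 0 \text{ on } [-3,3], \qquad \int f\,d\mu_{\mathrm{sc}} = 1, \qquad \int uf(u)\,d\mu_{\mathrm{sc}}(u) > 2 - \epsilon/2.
\]
Let $\sG := \{\|\bW\|_{\op} \leq 3\}$, and let $\bP := f(\bW)$ on $\sG$ and $\bP := \bI$ otherwise. The law of $\bW$ is invariant under conjugation by signed permutations. Hence $\EE[\bP \mid \sG] = a_N\bI$, and $a_N \to 1$ by the semicircle law.

For a unit vector $v$ and $E \geq 4$, the function $g(\bW) = v^\top(E\bI - \bW)^{-1}v$ is convex and $1$-Lipschitz on the convex set $\sG$. It extends to all symmetric matrices with both properties, by the formula $\inf_{\bW' \in \sG}(g(\bW') + \|\bW - \bW'\|_F)$. Talagrand's inequality applies to the extension, and also shows that $\EE[g \mid \sG] - \EE g = O(N^{-1/2})$. Summing over the finitely many terms of $f$ gives the hypothesis of Proposition~\ref{prop:rip}.

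Thus, with high probability, $\bM = \bD^{-1/2}\bP\bD^{-1/2}$ is $\beta$-incoherent for a constant $\beta$, and
\[
\frac1N\la \bW, \bM \ra = \frac1N\Tr\big(\bW f(\bW)\big) + o(1) > 2 - \epsilon/2.
\]
Since $\Tr(\bW) = 0$, the result follows from Theorem~\ref{thm:extension} with $\alpha < \epsilon/4$.
\end{proof}

\end{document}
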